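\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\title{Smooth diffeomorphisms that do not obey\\ the Milnor alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\maketitle

\begin{abstract}
A group obeys the Milnor alternative if each of its finitely generated subgroups has either polynomial or exponential growth. Navas asked whether the diffeomorphism group of a compact manifold obeys this alternative, and whether its subgroups of exponential growth always have uniformly exponential growth. Both questions are answered negatively for the $C^\infty$ diffeomorphisms of every manifold of dimension at least two. The examples preserve volume, and their generators can be taken arbitrarily close to the identity.
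\end{abstract}

\section{Introduction}

The \emph{growth function} of a group $G$ with finite generating set $S$ assigns to an integer $L$ the number $\gamma_S(L)$ of elements that are products of at most $L$ members of $S\cup S^{-1}$. Put
\[ h(S)=\lim_{L\to\infty}\frac{\log\gamma_S(L)}{L}. \]
The growth of $G$ is \emph{exponential} if $h(S)>0$, and \emph{uniformly exponential} if $h(S)$ has a positive lower bound over all finite generating sets. It is \emph{intermediate} if $h(S)=0$ and $\gamma_S$ is not bounded by a polynomial. By the theorems of Milnor {\bf\cite{Milnor}}, Wolf {\bf\cite{Wolf}} and Tits {\bf\cite{Tits}}, a linear group never has intermediate growth. Eskin, Mozes and Oh {\bf\cite{EMO}} showed that exponential growth is always uniform for linear groups in characteristic zero. Neither statement holds for abstract groups; the first counterexamples are due to Grigorchuk {\bf\cite{Grig84}} and to Wilson {\bf\cite{Wilson}}, respectively.

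A recurring theme in the study of group actions is the extent to which the diffeomorphism group of a compact manifold resembles a Lie group. In this context Navas {\bf\cite{NavasLaws}} records the following problem, under the name of the \emph{Milnor alternative}.

\begin{question}\label{question}
Let $M$ be a compact manifold. Must a finitely generated group of diffeomorphisms of $M$ have either polynomial or exponential growth? If its growth is exponential, must it be uniformly exponential?
\end{question}

In dimension one, the answer to the first part depends on regularity. Grigorchuk {\bf\cite{Grig85}} constructed a torsion-free group of intermediate growth, which acts faithfully on the interval by work of Grigorchuk and Mach\`i {\bf\cite{GM}}. Navas {\bf\cite{NavasGrowth}} realized this group by $C^1$ diffeomorphisms. He also proved that a finitely generated group of $C^{1+\alpha}$ diffeomorphisms of the interval, with $\alpha>0$, is virtually nilpotent if its growth is subexponential.

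In dimension two, Allcock {\bf\cite{Allcock}} and Skipper and Zaremsky {\bf\cite{SZ}} lifted the first Grigorchuk group to mapping class groups of surfaces of infinite type. The natural representatives of these lifts on the disc perform half turns in arbitrarily small subdiscs, so they are not of class $C^1$. For $C^\infty$ diffeomorphisms in dimension two and higher, both parts of Question \ref{question} appear to have remained open.

\begin{remark}
Two familiar examples do not decide the question. Thompson's group $F$ acts faithfully and smoothly on the circle {\bf\cite{GS}} and violates the Tits alternative {\bf\cite{BS}}, but its growth is exponential. The first Grigorchuk group contains $(\Z/2\Z)^n$ for every $n$, so by a theorem of Mann and Su {\bf\cite{MannSu}} it has no faithful action on a compact manifold.
\end{remark}

The present paper answers both parts of Question \ref{question} in every dimension greater than one.

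\begin{theorem}\label{main}
Let $M$ be a smooth manifold of dimension at least two, and let $U$ be a nonempty open subset of its interior, equipped with a volume form. The group of volume-preserving $C^\infty$ diffeomorphisms with compact support in $U$ contains each of the following:
\begin{itemize}
\item[i)] a two-generator group of intermediate growth;
\item[ii)] a five-generator group whose growth is exponential but not uniformly exponential;
\item[iii)] for any $f\colon\mathbb N\to[1,\infty)$ with $\frac1L\log f(L)\to0$, a five-generator group of intermediate growth such that $\gamma_S(L)>f(L)$ for infinitely many $L$.
\end{itemize}
In each case the generators can be taken arbitrarily $C^\infty$-close to the identity. If the volume form comes from a symplectic form, they can be taken to be Hamiltonian.
\end{theorem}

Slow growth requires many relations, and these are obtained by displacing small supports, which resembles one step of the mechanism that Novak {\bf\cite{Novak}} used to find relations among interval exchanges. Given a map that rotates each of finitely many intervals, he uses an iterate close to the identity to produce an element supported very near a finite set. If the rotations are irrational, another iterate moves this support off itself, and so the element commutes with a conjugate of itself. See {\bf\cite{DFG}} and {\bf\cite{Gouezel}} for later results on relations among interval exchanges.

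The feature of displacement that matters here is that it places no lower bound on the angle: a rotation as close to the identity as one likes will displace a support that is small enough. The construction below alternates the two choices infinitely often. A small ball calls for a much smaller angle, to keep the derivatives under control, and this angle calls for still smaller balls for the rotation to displace. Each generator is thus a smooth analogue of Novak's disjoint rotation maps, acting by twists in a family of disjoint balls. The main estimate, Proposition \ref{estimate}, shows that the resulting commutation relations force $h(S)$ to be small, however rapidly the angles decrease.

Several other ingredients have precedents. Nested discs permuted by rotations appear in Bowen and Franks {\bf\cite{BF}}, and smoothness through rapidly growing denominators is the device of Anosov and Katok {\bf\cite{AK}}. The recursion defining the generators and the idea of the cancellation argument come from Grigorchuk {\bf\cite{Grig84}}, {\bf\cite{Grig85}} and from the spinal groups of Bartholdi and \v{S}uni\'c {\bf\cite{BSunic}}. Here that argument must be carried out with unbounded branching and with generators of infinite order. Auxiliary groups are attached along a ray of a tree as in Kassabov and Pak {\bf\cite{KP}}, and growth is made non-uniform by conjugating generators away from one another as in Bartholdi and Erschler {\bf\cite{BE}}. Part (iii) is modelled on the corresponding result of {\bf\cite{Grig84}} for abstract groups. The method depends on cutoff functions and on rotations of balls, so it says nothing about real-analytic diffeomorphisms or about uniformity in dimension one.

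A group of intermediate growth is amenable but not elementary amenable {\bf\cite{Chou}}, so Theorem \ref{main} provides such groups among the smooth Hamiltonian diffeomorphisms of the disc. Moreover, any countable family of subexponential functions is eventually dominated by a single one. Part (iii) therefore yields uncountably many growth types among these groups.

\section{Proof of Theorem \ref{main}}

\subsection{Notation}

Let $m\geq 2$ be the dimension of $M$, and let $B$ be the closed unit ball of $\R^m$. A volume form or a symplectic form is a constant multiple of the standard one in a suitable chart containing $B$. It therefore suffices to construct diffeomorphisms of $\R^m$ that are supported in $B$. The \emph{support} of a bijection means the set of points that it moves. Bijections with pairwise disjoint supports commute, and their product is defined even if there are infinitely many of them. For a similarity $\sigma$ and a bijection $g$ supported in $B$, write
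\[ \sigma[g]=\sigma g\sigma^{-1}. \]
This is a copy of $g$ supported in $\sigma(B)$.

Identify $\R^m$ with $\mathbb C^{m/2}$ or $\mathbb C^{(m-1)/2}\times\R$, according to the parity of $m$. Let $R_\theta$ multiply all the complex coordinates by $\exp(2\pi\sqrt{-1}\,\theta)$, and let $\mathbf e=(1,0,\ldots,0)$. Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac25]$ and $0$ on $[\frac12,\infty)$. The \emph{twists}
\[ \tau^\theta(z)=R_{\theta\chi(|z|)}(z),\qquad \theta\in\R, \]
form the flow of a smooth vector field $Z$ that vanishes outside $\frac12B$. They act isometrically on each sphere about the origin, so they preserve volume. If $m$ is even, then $Z$ is the Hamiltonian vector field of a radial function. Since $\chi$ takes every value in $[0,1]$, the map $\tau^\theta$ has infinite order whenever $\theta\neq0$.

For an integer $p\geq4$ and $i\in\Z/p\Z$, define similarities
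\[ \sigma^p_i(z)=R_{i/p}\Big(\frac{\mathbf e}{4}+\frac{z}{4p}\Big),
\qquad \kappa(z)=\frac{3\mathbf e}{4}+\frac z8 . \]
The balls $\sigma_i^p(B)$ have radius $1/(4p)$, and their centers are at least $\frac12\sin(\pi/p)\geq 1/p$ apart, so they are pairwise disjoint. They lie in $\frac25B$, where $\tau^{1/p}$ agrees with $R_{1/p}$. Hence $\tau^{1/p}\sigma^p_i=\sigma^p_{i+1}$ on $B$. For all $g,g'$ supported in $B$, this gives the \emph{displacement relations}
\begin{equation}\label{displace}
\tau^{1/p}\,\sigma^p_i[g]\,\tau^{-1/p}=\sigma^p_{i+1}[g],
\qquad
\sigma^p_i[g]\,\sigma^p_j[g']=\sigma^p_j[g']\,\sigma^p_i[g]\quad(i\neq j).
\end{equation}
The ball $\kappa(B)$ lies in $B$ and is disjoint from $\frac12B$.

For an integer vector $u$, let $|u|$ be the sum of the absolute values of its entries. A \emph{subquotient} of a group is a quotient of one of its subgroups. If $\langle S'\rangle$ is a subquotient of $\langle S\rangle$, with $S$ and $S'$ finite, then lifting the generators shows that $\gamma_{S'}(L)\leq\gamma_S(CL)$ for some constant $C$.

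\subsection{Construction of the generators}

Fix a sequence $\omega_0,\omega_1,\ldots$ of surjective homomorphisms $\Z^2\to\Z$ in which every such homomorphism occurs infinitely often. In particular, every $v\in\Z^2$ lies in $\ker\omega_n$ for infinitely many $n$. Put $\|\omega\|=\max(|\omega(1,0)|,|\omega(0,1)|)$, and set $\|\omega_{-1}\|=1$ by convention.

Fix also an integer $\nu\geq1$, which will control the distance to the identity. Choose integers $p_j\geq j+4$, for $j=0,1,2,\ldots$ in turn, so that
\begin{equation}\label{fast}
p_j\ \geq\ 2^{j+\nu}\,\|\omega_{j-1}\|\,(8/\rho_j)^{j+\nu}\,\|Z\|_{C^{j+\nu}},
\qquad\text{where } \rho_j=\prod_{i<j}\frac1{4p_i}.
\end{equation}
Here the $C^l$ norm is the supremum of the operator norms of the derivatives of order at most $l$. Write
\[ a_n=\tau^{1/p_n},\qquad \sigma_{n,i}=\sigma_i^{p_n},\qquad
\lambda_n=\kappa[a_n],\qquad \mu_n=\kappa\big[\sigma_{n,0}[a_{n+1}]\big]. \]
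By \eqref{displace}, the map $a_n^{p_n}$ and the maps $\sigma_{n,i}[a_{n+1}]$ generate an abelian subgroup of finite index in $\langle a_n,\sigma_{n,0}[a_{n+1}]\rangle$. Thus the group $\Lambda_n=\langle\lambda_n,\mu_n\rangle$ has polynomial growth.

An \emph{address} of length $n\geq0$ is a string $x=x_0\cdots x_{n-1}$ with $x_j\in\Z/p_j\Z$. Strings such as $\mathtt{0}^n\mathtt{1}$ and $\mathtt{2}^n$ are addresses, the exponent denoting repetition. Put
\[ \sigma_x=\sigma_{0,x_0}\circ\cdots\circ\sigma_{n-1,x_{n-1}},\qquad E_x=\sigma_x\kappa(B). \]
The similarity $\sigma_x$ has ratio $\rho_n$. If $x$ is a proper prefix of $y$, then $\sigma_y(B)\subseteq\sigma_x(\frac12B)$. If neither address is a prefix of the other, then $\sigma_x(B)$ and $\sigma_y(B)$ are disjoint. It follows that the balls $E_x$ are pairwise disjoint, and that
\begin{equation}\label{prefix}
E_y\cap\sigma_x(\tfrac12B)=\emptyset\quad\text{unless $x$ is a proper prefix of $y$.}
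\end{equation}

Let $\Omega$ be the compact space $\prod_{j\geq0}\Z/p_j\Z$, and let $\eta|n$ denote the prefix of length $n$ of $\eta\in\Omega$. For $v\in\Z^2$ and $\eta\in\Omega$, define $a=a_0$ and
\begin{equation}\label{generators}
b(v)=\prod_{n\geq0}\sigma_{\mathtt0^n\mathtt1}\big[a_{n+1}^{\omega_n(v)}\big],\qquad
c=\prod_{n\geq1}\sigma_{\mathtt2^n}[\lambda_n],\qquad
d^\eta=\prod_{n\geq1}\sigma_{\eta|n}[\mu_n].
\end{equation}
In each product the factors have disjoint supports. In particular, $v\mapsto b(v)$ is a homomorphism. The groups to be studied are
\[ \Gamma=\langle a,\,b(1,0),\,b(0,1)\rangle
\quad\text{and}\quad G_\eta=\langle S_\eta\rangle,
\quad\text{where } S_\eta=\{a,\,b(1,0),\,b(0,1),\,c,\,d^\eta\}. \]

\begin{lemma}\label{smooth}
The elements of $S_\eta$ are volume-preserving $C^\infty$ diffeomorphisms supported in $\frac12B$, and they are Hamiltonian if $m$ is even. They tend to the identity in the $C^\infty$ topology as $\nu\to\infty$, uniformly in $\eta$.
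\end{lemma}

\begin{proof}
Each element of $S_\eta$ is a product of factors $\sigma[a_j^k]$, where $|k|\leq\|\omega_{j-1}\|$ and $\sigma$ is a similarity of ratio $\rho_j$ or $\rho_j/8$. Within one product, each index $j$ occurs at most once, and the balls $\sigma(B)$ are pairwise disjoint. The factor $\sigma[a_j^k]$ is the time-one map of the vector field $(k/p_j)\,\sigma_*Z$, and \eqref{fast} gives
\[ \Big\|\frac{k}{p_j}\,\sigma_*Z\Big\|_{C^{j+\nu}}
\leq\frac{\|\omega_{j-1}\|}{p_j}\,(8/\rho_j)^{j+\nu}\,\|Z\|_{C^{j+\nu}}\leq2^{-j-\nu}. \]
The sum of these fields therefore converges in every $C^l$ norm to a smooth field $Y$, with $\|Y\|_{C^\nu}\leq2^{1-\nu}$. On each of the balls $\sigma(B)$ the field $Y$ agrees with the corresponding summand, and it vanishes off their union. Hence the time-one map of $Y$ is the given product.

Every summand is divergence-free and vanishes outside $\frac12B$, so the same holds for $Y$. If $m$ is even, each $\sigma$ multiplies the symplectic form by a constant, so the summands and $Y$ are symplectic. Then $Y$ has a Hamiltonian on $\R^m$. This function is constant on the connected set $\R^m\setminus\frac12B$, so it can be chosen to vanish there.
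\end{proof}

Let $b_n(v)$, $c_n$ and $d_n$ be the bijections given by \eqref{generators} after the first $n$ terms are deleted from each of the sequences $(p_j)$, $(\omega_j)$ and $(\eta_j)$. The dependence of $d_n$ on $\eta$ is suppressed. Then $b_0=b$, $c_0=c$, $d_0=d^\eta$, and
\begin{equation}\label{recursion}
\begin{gathered}
b_n(v)=\sigma_{n,0}[b_{n+1}(v)]\;\sigma_{n,1}\big[a_{n+1}^{\omega_n(v)}\big],\\
c_n=\sigma_{n,2}[\lambda_{n+1}c_{n+1}],\qquad
d_n=\sigma_{n,\eta_n}[\mu_{n+1}d_{n+1}].
\end{gathered}
\end{equation}
The maps $a_n$, $b_n(v)$, $c_n$ and $d_n$ are supported in $\frac12B$, so they commute with every element of $\Lambda_n$.

Let $\Gamma_n=\langle a_n,b_n(\Z^2)\rangle$, so that $\Gamma_0=\Gamma$. By \eqref{displace} and \eqref{recursion}, the maps $b_n(v)$ and $a_n^{-1}b_n(v)a_n$ preserve the ball $\sigma_{n,0}(B)$. They act on it as copies of $b_{n+1}(v)$ and $a_{n+1}^{\omega_n(v)}$, respectively. Since $\omega_n$ is onto, the following holds:
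\begin{itemize}
\item[$(\ast)$] a subgroup of $\Gamma_n$ preserves $\sigma_{n,0}(B)$ and acts on it as $\sigma_{n,0}[\Gamma_{n+1}]$.
\end{itemize}

\begin{lemma}\label{superpoly}
The growth of $\Gamma$ is not bounded by a polynomial.
\end{lemma}

\begin{proof}
By $(\ast)$ and induction, each $\Gamma_n$ is a subquotient of $\Gamma$. Choose $v$ with $\omega_n(v)=1$, so that $b_n(v)$ has infinite order. By \eqref{displace}, the conjugates $a_n^{2i}b_n(v)a_n^{-2i}$ with $0\leq i<\lfloor p_n/2\rfloor$ have pairwise disjoint supports. They therefore generate a free abelian group of rank $\lfloor p_n/2\rfloor$, and these ranks are unbounded.
\end{proof}

\begin{lemma}\label{conjugate}
The group $\Gamma$ acts on the set of addresses, preserving lengths and prefixes, and hence acts on $\Omega$. The action on addresses of each given length is transitive. For $g\in\Gamma$ and $\eta\in\Omega$, we have $g\,d^\eta g^{-1}=d^{g\eta}$, and consequently $G_{g\eta}=G_\eta$.
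\end{lemma}

\begin{proof}
Let $a$ act on a nonempty address by adding $1$ to its first letter. Let $b(v)$ act on an address having $\mathtt0^n\mathtt1$ as a proper prefix by adding $\omega_n(v)$ to the letter after this prefix; an address has at most one prefix of this form. Let both maps fix all remaining addresses. These permutations preserve lengths and prefixes. From \eqref{prefix} and the identity $a_n\sigma_{n,i}=\sigma_{n,i+1}$ on $B$, we obtain
\begin{equation}\label{equivariant}
g\circ\sigma_x\kappa=\sigma_{gx}\kappa\quad\text{on } B
\end{equation}
for every address $x$, when $g=a$ or $g=b(v)$. Thus the permutations just defined are those induced on the disjoint balls $E_x$. They therefore extend to an action of $\Gamma$, and \eqref{equivariant} holds for all $g\in\Gamma$. Since $\mu_n$ is supported in $\kappa(B)$, it follows that $g\,\sigma_x[\mu_n]\,g^{-1}=\sigma_{gx}[\mu_n]$. This gives the formula for $g\,d^\eta g^{-1}$.

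Transitivity is proved by induction on the length $l$, for all the groups $\Gamma_n$ at once, each acting on the addresses of its own shifted sequence. A power of $a_n$ changes the first letter of a given address to $\mathtt0$. By $(\ast)$ and the inductive hypothesis for $\Gamma_{n+1}$, a further element of $\Gamma_n$ then changes the address to $\mathtt0^l$.
\end{proof}

\subsection{Growth of the groups $G_\eta$}

Let $\mathbf 2$ and $\mathbf 3$ denote the constant sequences $\mathtt{222}\cdots$ and $\mathtt{333}\cdots$ in $\Omega$.

\begin{lemma}\label{exponential}
The group $G_{\mathbf 2}$ has exponential growth.
\end{lemma}

\begin{proof}
Write $d=d^{\mathbf2}$. Given $l\geq1$, choose $n\geq1$ with $p_n\geq l$. The maps $c$ and $d$ preserve $E_{\mathtt2^n}$, and in the coordinate $\sigma_{\mathtt2^n}\kappa$ they act on it as $a_n$ and $\sigma_{n,0}[a_{n+1}]$. For $\epsilon_0,\ldots,\epsilon_{l-1}\in\{0,1\}$, the product $d^{\epsilon_0}c\,d^{\epsilon_1}c\cdots d^{\epsilon_{l-1}}c$ therefore acts on this ball as
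\[ \Big(\prod_{i=0}^{l-1}\sigma_{n,i}[a_{n+1}^{\epsilon_i}]\Big)\,a_n^{\,l}. \]
These $2^l$ maps are distinct, so $\gamma_{S_{\mathbf2}}(2l)\geq2^l$.
\end{proof}

All the upper bounds come from the next statement, whose proof is given in Section \ref{counting}.

\begin{proposition}\label{estimate}
For every $\epsilon>0$ there is an integer $l$ such that $h(S_\eta)\leq\epsilon$ whenever $\eta$ begins with $\mathtt3^l$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
(i) By Proposition \ref{estimate}, we have $h(S_{\mathbf3})=0$. Thus the subgroup $\Gamma$ of $G_{\mathbf3}$ has subexponential growth, and by Lemma \ref{superpoly} its growth is intermediate. To reduce the number of generators to two, take any $p\geq4$ and set
\[ r=\tau^{1/p},\qquad g=\sigma^p_0[a]\;\sigma^p_1[b(1,0)]\;\sigma^p_2[b(0,1)]. \]
By \eqref{displace}, the group generated by $r$ and all the $\sigma_i^p[\Gamma]$ has a subgroup of finite index that is a quotient of $\Z\times\Gamma^p$, the factor $\Z$ corresponding to $r^p$. Hence its subgroup $\langle r,g\rangle$ has subexponential growth. The maps $g$, $r^{-1}gr$ and $r^{-2}gr^2$ preserve $\sigma_0^p(B)$ and act on it as copies of the three generators of $\Gamma$. Thus $\Gamma$ is a subquotient of $\langle r,g\rangle$, and $\langle r,g\rangle$ has intermediate growth.

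\medskip
(ii) The group $G_{\mathbf2}$ has exponential growth by Lemma \ref{exponential}. Given $\epsilon>0$, take $l$ as in Proposition \ref{estimate}. By Lemma \ref{conjugate}, there is $g\in\Gamma$ such that $g\mathbf2$ begins with $\mathtt3^l$, and $S_{g\mathbf2}$ generates the same group $G_{\mathbf2}$. Since $h(S_{g\mathbf2})\leq\epsilon$, the growth is not uniformly exponential.

\medskip
(iii) For $k\geq1$, let $U_k$ be the set of $\eta\in\Omega$ such that $\gamma_{S_\eta}(L)>f(L)$ for some $L\geq k$. If $\eta|n=\eta'|n$, then $d^\eta$ and $d^{\eta'}$ preserve the ball $\sigma_{\eta|n}(B)$, of radius $\rho_n$, and agree outside it. Thus $d^\eta$ and its inverse depend continuously on $\eta$ in the uniform topology. Words that represent distinct maps for $\eta$ therefore do so for all nearby sequences, and $U_k$ is open. By Lemmas \ref{conjugate} and \ref{exponential}, the set $U_k$ contains the $\Gamma$-orbit of $\mathbf2$, which is dense.

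Let $V_k$ be the interior of $\{\eta\colon h(S_\eta)\leq1/k\}$. To see that $V_k$ is dense, let $x$ be an address of length $n$, and choose $g\in\Gamma$ with $g(\mathtt3^n)=x$. Let $t$ be the word length of $g$ in the three generators of $\Gamma$. For any $\eta$, each element of $S_{g\eta}$ has length at most $2t+1$ with respect to $S_\eta$, so
\[ h(S_{g\eta})\leq(2t+1)\,h(S_\eta). \]
By Proposition \ref{estimate}, if $l\geq n$ is large enough, then every sequence beginning with $g(\mathtt3^l)$ lies in $V_k$. These sequences begin with $x$, so $V_k$ is dense.

By the Baire category theorem, some $\eta$ lies in all the sets $U_k$ and $V_k$. Then $h(S_\eta)=0$, and $\gamma_{S_\eta}(L)>f(L)$ for infinitely many $L$. Since $G_\eta$ contains $\Gamma$, its growth is intermediate.

\medskip
The assertions about volume, Hamiltonians and closeness to the identity follow from Lemma \ref{smooth}. In case (i), one first takes $p$ large, so that $r$ is close to the identity, and then takes $\nu$ large in terms of $p$.
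\end{proof}

\subsection{Counting the elements of a ball}\label{counting}

It remains to prove Proposition \ref{estimate}. The relations \eqref{displace} are used to split a word into words that act on smaller balls. It will be shown that, after a number of splittings independent of the length of the word, the result is described by few integers in comparison with that length.

\begin{proof}[Proof of Proposition \ref{estimate}]
Fix an integer $A\geq1$, and put $Q=(2A+1)^2$ and $T=2QA$. By the choice of the sequence $(\omega_n)$, there are integers $0=n_0<n_1<\cdots<n_T=N$ such that:
\begin{itemize}
\item for each $\iota<T$ and each $v\in\Z^2$ with $|v|\leq A$, there is $j$ with $n_\iota\leq j<n_{\iota+1}$ and $\omega_j(v)=0$;
\item $\|\omega_N\|=1$.
\end{itemize}
Assume that $\eta$ begins with $\mathtt3^{N+2}$. It will be shown that
\begin{equation}\label{goal}
h(S_\eta)\leq\frac{2+10\log(2A+1)}{A}.
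\end{equation}
This suffices, since the right side tends to $0$ as $A\to\infty$.

\medskip
\noindent\emph{Step 1: Splitting.} For $n\leq N+1$ we have $\eta_n=3$, so by \eqref{recursion} the maps $b_n(v)$, $c_n$ and $d_n$ have disjoint supports. Hence
\[ \phi_n(v,\alpha,\beta)=b_n(v)\,c_n^\alpha\,d_n^\beta \]
defines a homomorphism on $\Z^4=\Z^2\times\Z\times\Z$. An \emph{expression of level $n$} is a formal product
\[ w=\phi_n(u_0)\,a_n^{k_1}\,\phi_n(u_1)\cdots a_n^{k_t}\,\phi_n(u_t),\qquad t\geq0, \]
where $k_j\in\Z$ and $u_j\in\Z^4$, with $u_j=0$ allowed. The factors $a_n^{k_j}$ are its \emph{rotations}, and the factors $\phi_n(u_j)$ are its \emph{blocks}. If $u=(v,\alpha,\beta)$, then the block $\phi_n(u)$ has \emph{size} $|u|$ and \emph{type} $v$. It is \emph{active} if $v\neq0$.

Let $n\leq N$, and put $K_j=k_1+\cdots+k_j$, with $K_0=0$. As a map, $w$ is the product of the conjugates $a_n^{K_j}\phi_n(u_j)a_n^{-K_j}$, taken in order, multiplied on the right by $a_n^{K_t}$. By \eqref{displace} and \eqref{recursion},
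\begin{align*}
a_n^{K}\phi_n(v,\alpha,\beta)\,a_n^{-K}
={}&\sigma_{n,K}[b_{n+1}(v)]\;\sigma_{n,K+1}\big[a_{n+1}^{\omega_n(v)}\big]\\
&\cdot\sigma_{n,K+2}[\lambda_{n+1}^\alpha c_{n+1}^\alpha]\;\sigma_{n,K+3}[\mu_{n+1}^\beta d_{n+1}^\beta].
\end{align*}
For each $i\in\Z/p_n\Z$, list in order the factors that appear inside $\sigma_{n,i}[\,\cdot\,]$. The powers of $\lambda_{n+1}$ and $\mu_{n+1}$ commute with the factors of the other kinds, so they can be gathered on the left, keeping their order, into an element $\ell_i\in\Lambda_{n+1}$. Next delete the factors $a_{n+1}^{\omega_n(v)}$ for which $\omega_n(v)=0$. The surviving powers of $a_{n+1}$ cut the rest of the list into runs, possibly empty, of factors $b_{n+1}(v)$, $c_{n+1}^\alpha$ and $d_{n+1}^\beta$. Replace each run by a single block, adding the corresponding vectors in $\Z^4$. This produces expressions $w_i$ of level $n+1$ such that, as maps,
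\begin{equation}\label{split}
w=\Big(\prod_{i\in\Z/p_n\Z}\sigma_{n,i}[\ell_i\,w_i]\Big)\,a_n^{K_t}.
\end{equation}

Now let $g\in G_\eta$ have length at most $L$ with respect to $S_\eta$. It is represented by an expression of level $0$ with $\sum|u_j|+\sum|k_j|\leq L$. Let $W_0$ consist of this one expression, and for $n\leq N$ obtain $W_{n+1}$ by splitting every expression in $W_n$. Thus $W_n$ is a family of $P_n=p_0\cdots p_{n-1}$ expressions, indexed by the addresses of length $n$. The following facts are immediate from the procedure:
\begin{itemize}
\item[(a)] The sizes of all the blocks in $W_n$ have sum at most $L$. Each element $\ell_i$ that arises in splitting $W_n$ has length at most $L$ in the generators $\lambda_{n+1},\mu_{n+1}$.
\item[(b)] The rotations in $W_{n+1}$ correspond bijectively to the blocks in $W_n$ whose type lies outside $\ker\omega_n$. The absolute values of their exponents have sum at most $\|\omega_n\|L$. The number of blocks in $W_{n+1}$ equals the number of these rotations plus $P_{n+1}$.
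\item[(c)] Each active block in $W_n$, of type $v$, passes the factor $b_{n+1}(v)$ to exactly one block in $W_{n+1}$. The type of a block in $W_{n+1}$ is the sum of the vectors that it receives in this way.
\end{itemize}

\medskip
\noindent\emph{Step 2: Few active blocks remain.} Let $s_n$ be the number of active blocks in $W_n$, and for $v\neq0$ let $s_n(v)$ be the number of blocks of type $v$. By (a), we have $s_n\leq L$.

Partition the active blocks of $W_n$ into classes according to the block of $W_{n+1}$ assigned to them in (c). There are at least $s_{n+1}$ classes. Hence $s_{n+1}\leq s_n$, and at most $2(s_n-s_{n+1})$ blocks belong to classes with more than one member. A block that is alone in its class gives rise to a block of the same type. Therefore
\begin{equation}\label{persist}
s_n(v)\leq s_{n+1}(v)+2(s_n-s_{n+1}).
\end{equation}
If $v\neq0$ and $\omega_n(v)=0$, then by (b) there are at most $s_n-s_n(v)+P_{n+1}$ blocks in $W_{n+1}$. Thus
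\begin{equation}\label{cancel}
s_n(v)\leq(s_n-s_{n+1})+P_{n+1}\qquad\text{if }\omega_n(v)=0.
\end{equation}

Since $L\geq s_0\geq s_1\geq\cdots\geq s_N\geq0$, there is an index $\iota<T$ such that
\[ \Delta=s_{n_\iota}-s_{n_{\iota+1}}\leq L/T. \]
Given $v$ with $0<|v|\leq A$, choose $j$ with $n_\iota\leq j<n_{\iota+1}$ and $\omega_j(v)=0$. Summing \eqref{persist} over $n_\iota\leq n<j$ and then applying \eqref{cancel} at level $j$ gives
\[ s_{n_\iota}(v)\leq2(s_{n_\iota}-s_j)+(s_j-s_{j+1})+P_{j+1}\leq2\Delta+P_N. \]
There are at most $Q$ such vectors $v$. By (a), at most $L/A$ blocks in $W_{n_\iota}$ have a type $v$ with $|v|>A$. It follows that
\begin{equation}\label{few}
s_N\leq s_{n_\iota}\leq\frac LA+Q\Big(\frac{2L}{T}+P_N\Big)=\frac{2L}{A}+QP_N.
\end{equation}

\medskip
\noindent\emph{Step 3: The count.} By repeated use of \eqref{split}, the map $g$ is determined by the following data:
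\begin{itemize}
\item[(I)] the integers $K_t$ and the elements $\ell_i$ obtained from each expression in $W_0,\ldots,W_N$;
\item[(II)] the number of rotations in each expression of $W_{N+1}$;
\item[(III)] the list, in a fixed order, of all the exponents of rotations and all the coordinates of blocks in $W_{N+1}$.
\end{itemize}

The number of items in (I) and (II) does not depend on $L$. By (a) and (b), each of them is either an integer bounded in absolute value by a constant times $L$, or an element of length at most $L$ in one of the groups $\Lambda_1,\ldots,\Lambda_{N+1}$. These groups have polynomial growth. Hence the number of possibilities for (I) and (II) is bounded by a polynomial in $L$.

By (b), the family $W_{N+1}$ has at most $s_N$ rotations and at most $s_N+P_{N+1}$ blocks, and each block has four coordinates. By \eqref{few}, the list (III) therefore has at most
\[ q=\lfloor10L/A\rfloor+5QP_N+4P_{N+1} \]
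entries. Append zeros to make it a vector $y\in\Z^q$; its original length is determined by (II). Since $\|\omega_N\|=1$, facts (a) and (b) give $|y|\leq2L$. The number of such vectors is at most
\[ \sum_{y\in\Z^q}e^{(2L-|y|)/A}
=e^{2L/A}\Big(1+\frac{2}{e^{1/A}-1}\Big)^{q}
\leq e^{2L/A}(2A+1)^q. \]
Consequently, $\gamma_{S_\eta}(L)$ is at most a polynomial in $L$ times $e^{2L/A}(2A+1)^{10L/A}$. Taking logarithms, dividing by $L$ and letting $L\to\infty$ gives \eqref{goal}.
\end{proof}

\end{document}
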